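\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{R}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\na}{\nabla}\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\mathrm{d}}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\title{On the pseudolocality and uniqueness of complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
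\maketitle

\begin{abstract}
We prove Perelman's entropy monotonicity, differential Harnack inequality and pseudolocality theorem for complete Ricci flows in all dimensions, with no bound on the curvature. As an application, we show that every complete Ricci flow whose initial metric has bounded curvature and positive injectivity radius is Shi's solution. In particular, a complete Ricci flow starting from Euclidean space is static, which answers a question of B.-L. Chen.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M^n$ be a connected manifold. A family of metrics $(g(t))_{t\in[0,T]}$, smooth on $M\times[0,T]$, is a Ricci flow if
\[
\partial_t g(t)=-2\Ric(g(t)),
\]
and the flow is called complete if every $g(t)$ is complete. Hamilton \cite{Ham82} showed that a metric on a closed manifold determines a unique solution for a short time. For a complete initial metric with bounded curvature, Shi \cite{Shi89} constructed a complete solution with bounded curvature. Chen and Zhu \cite{CZ06} proved that there is only one solution of this kind.

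The strong uniqueness problem asks whether the curvature bound at positive times is needed. The heat equation on $\R^n$ has nonzero solutions with zero initial data, but for the Ricci flow one may hope that completeness takes the place of a growth condition. Chen \cite{Che09} confirmed this for noncollapsed three-manifolds with bounded nonnegative curvature. He asked whether every complete Ricci flow starting from the Euclidean space $\R^n$, $n\ge4$, is static. On surfaces, uniqueness was settled in full by Topping \cite{Top15}. The three-dimensional estimates of Chen, and those of Simon and Topping \cite{ST22}, rest on Hamilton--Ivey pinching, which is not available for general flows in higher dimensions. The results known to us in general dimension all restrict the flow at positive times. Kotschwar \cite{Kot14,Kot17} allows quadratic growth of the curvature, Lee \cite{Lee25} assumes $|\Rm|\le C/t$, and Cheng and Zhang \cite{ChZ23} answer Chen's question for flows that are complete with respect to Perelman's $\mathcal L$-length.

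The missing ingredient is a pseudolocality theorem. Perelman \cite[Theorem 10.1]{Per02} proved one for closed flows. It was extended to complete flows with bounded curvature by Chau, Tam and Yu \cite{CTY11}, and sharpened by Wang \cite{Wan20}. These proofs use the curvature bound to justify a Harnack inequality for the conjugate heat equation. On an arbitrary complete flow, the distance function provides cutoff functions for the heat operator, but none for its conjugate.

In this paper, we remove the curvature bound. Some of our local statements use the idea of Fang and Li \cite{FL25} that, in the absence of curvature bounds, spacetime points should be compared through their conjugate heat kernel measures $\nu_{x^*;s}$. They define a spacetime distance on closed flows from the monotonicity of the Wasserstein distance $d^s_{W_1}$ between these measures; see also \cite{MT10,Bam20}. We need only the distance to a point of the initial slice, for which their formula becomes the following.

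\begin{defn}\label{def:dstar}
Let $\XX=\{M^n,(g(t))_{t\in[0,T]}\}$ be a complete Ricci flow. For $x_0^*=(x_0,0)$ and $x^*=(x,t)$, set
\[
d^*(x_0^*,x^*):=\max\Big\{\sqrt t,\ d^0_{W_1}(\delta_{x_0},\nu_{x^*;0})\Big\}=\max\Big\{\sqrt t,\ \int_M d_0(x_0,\cdot)\,\dd\nu_{x^*;0}\Big\}.
\]
We write $B^*(x_0^*,r):=\{x^*\mid d^*(x_0^*,x^*)<r\}$, and $B^*_t(x_0^*,r)\subset M$ for its slice at time $t$.
\end{defn}

Proposition \ref{prop:heat} shows that this definition makes sense on every complete flow. Our first result concerns the local entropies $\bmu$ and $\bnu$, which are recalled in Section \ref{sec:pre}. It assumes nothing about the curvature, even near $x_0$.

\begin{thm}[Entropy monotonicity]\label{thm:entropy}
There is a universal constant $C_1$ such that the following statements hold for every complete Ricci flow $\XX$, every $t\in(0,T]$ and every $\tau>0$.
\begin{enumerate}
\item $\bmu(M,g(t),\tau)\ge\bmu(M,g(0),\tau+t)$.
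\item If $x_0\in M$ and $r^2\ge\max\{C_1t,\tau+t\}$, then
\[
\bmu\big(B^*_t(x_0^*,r/2),g(t),\tau\big)\ge\bmu\big(B_0(x_0,r),g(0),\tau+t\big)-C_1tr^{-2}.
\]
\end{enumerate}
\end{thm}

The pointwise form of the monotonicity holds in the same generality.

\begin{thm}[Differential Harnack inequality]\label{thm:harnack}
Let $\XX$ be a complete Ricci flow, and let $(x,b)\in M\times(0,T]$. Write its minimal heat kernel as $K(x,b;\cdot,t)=(4\pi\tau)^{-n/2}e^{-f}$, where $\tau=b-t$. Then
\[
\tau\big(2\Delta f-|\na f|^2+\scal\big)+f-n\le0\qquad\text{on } M\times[0,b).
\]
\end{thm}

Theorems \ref{thm:entropy} and \ref{thm:harnack} are proved in Section \ref{sec:entropy}. They are the basis of the next result, which is proved in Section \ref{sec:pseudo}.

\begin{thm}[Pseudolocality]\label{thm:pseudo}
For every $\alpha>0$ there is $\ep=\ep(n,\alpha)>0$ with the following property. Let $\XX=\{M^n,(g(t))_{t\in[0,T]}\}$ be a Ricci flow, and suppose that for some $x_0\in M$ and $r>0$,
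\[
T\le\ep^2r^2\qquad\text{and}\qquad\bnu\big(B_0(x_0,r),g(0),2T\big)\ge-\ep.
\]
\begin{enumerate}
\item If $\XX$ is complete, then $|\Rm|\le\alpha/t$ at every point of $B^*(x_0^*,r/4)$ with $t>0$.
\item If $B_t(x_0,r)$ is relatively compact in $M$ for each $t\in[0,T]$, then $|\Rm|\le\alpha/t$ on $B_t(x_0,r/10)$ for each $t\in(0,T]$.
\end{enumerate}
\end{thm}

Perelman's hypotheses, namely $\scal\ge-r^{-2}$ and an almost Euclidean isoperimetric inequality on $B_0(x_0,r)$, imply the entropy assumption for small $T/r^2$; see Lemma \ref{lem:iso}. Part (b) applies to all complete flows, and to incomplete ones as long as the balls stay relatively compact.

As an application, we obtain strong uniqueness in every dimension.

\begin{thm}[Strong uniqueness]\label{thm:unique}
Let $(M^n,g_0)$ be complete with bounded curvature. Assume that its universal cover $\widetilde M$ has positive injectivity radius or, more generally, that for some $p\in\widetilde M$,
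\begin{equation}\label{eq:inj}
\limsup_{L\to\infty}\ \frac{L}{\log L}\,\inf_{B(p,L)}\inj_{\widetilde M}=\infty.
\end{equation}
Let $(\bar g(t))_{t\in[0,\bar T)}$ be Shi's solution, that is, the maximal complete Ricci flow from $g_0$ with bounded curvature on compact time intervals. Then every complete Ricci flow $(g(t))_{t\in[0,T]}$ with $g(0)=g_0$ satisfies $g(t)=\bar g(t)$ for all $t\in[0,T]\cap[0,\bar T)$.
\end{thm}

\begin{cor}\label{cor:euclid}
For every $n$, each complete Ricci flow starting from the Euclidean space $\R^n$ is static.
\end{cor}

Theorem \ref{thm:unique} also covers homogeneous manifolds, ALE spaces, covers of closed manifolds, and all complete manifolds with bounded nonpositive curvature. It is proved in Section \ref{sec:unique}.

We now describe the method. The Wasserstein term in Definition \ref{def:dstar} is $1$-Lipschitz at each time, and is an increasing limit of solutions of the heat equation, whatever the curvature may be. Similar features appear in the notion of a \emph{position function}, which is a proper $1$-Lipschitz supersolution; the basic example is built from the Riemannian distance. A position function bounds from above any solution $U$ of $\square U=-\frac12U^2$, no matter how large $U$ is far away. We add such a potential $U$ to the scalar curvature, both in the conjugate heat equation and in Perelman's Harnack quantity. The new terms in the evolution of that quantity combine to
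\[
2U-\tau\,\square U,
\]
which involves only the \emph{forward} heat operator. By making $U$ large far away, we absorb the conjugate heat flow before it leaves a compact set, at a cost controlled by the position function.

Several ingredients have earlier sources. Harnack inequalities with a potential go back to Li and Yau \cite{LY86}. The Keller--Osserman type barrier for $U$ is of the kind used by Chen \cite{Che09} for the scalar curvature. Wang \cite{Wan18} obtained local monotonicity by flowing an entropy minimizer backward, and Chan, Ma and Zhang \cite{CMZ23} localized the entropy by heat kernels; both works assume bounded curvature. The point selection in Section \ref{sec:pseudo} is adapted from Perelman's.

\subsection*{Organization of the paper}

Section \ref{sec:pre} fixes the notation and collects known results. In Section \ref{sec:position}, we construct position functions and relate them to $d^*$. Section \ref{sec:entropy} introduces the absorbing potential and contains the proofs of Theorems \ref{thm:entropy} and \ref{thm:harnack}. Theorem \ref{thm:pseudo} is proved in Section \ref{sec:pseudo}, and Theorem \ref{thm:unique} in Section \ref{sec:unique}. In Section \ref{sec:further}, we derive a noncollapsing theorem and comment on the hypotheses.

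\section{Preliminaries}\label{sec:pre}

Throughout, $\XX=\{M^n,(g(t))_{t\in[0,T]}\}$ is a Ricci flow on a connected manifold without boundary, with $n\ge2$ and $T<\infty$. Completeness is assumed only where stated. We write $d_t$ and $B_t(x,r)$ for the distance and the open balls of $g(t)$, and we normalize $|\Rm|$ so that it bounds the sectional curvatures.

\subsection*{Heat kernels and distance functions}

Set $\square=\partial_t-\Delta$ and $\square^*=-\partial_t-\Delta+\scal$. The minimal heat kernel $K(x,t;y,s)$ is the increasing limit of the Dirichlet heat kernels of an exhaustion of $M$. For $x^*=(x,t)$ and $s<t$, we put $\dd\nu_{x^*;s}=K(x,t;\cdot,s)\,\dd V_{g(s)}$ and $\nu_{x^*;t}=\delta_x$. These measures have mass at most $1$. If $\phi$ is bounded and continuous, then
\[
P\phi(x^*):=\int_M\phi\,\dd\nu_{x^*;0}
\]
is a bounded solution of $\square u=0$ with initial value $\phi$. It is continuous up to $t=0$, and smooth up to $t=0$ if $\phi$ is smooth.

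For a continuous function $F$, we say that $\square F\ge a$ at a point \textbf{in the barrier sense} if there is a smooth $\hat F\ge F$ near this point such that $\hat F=F$ and $\square\hat F\ge a$ at the point. If $F$ is $1$-Lipschitz at that time, then automatically $|\na\hat F|\le1$ at the point. The maximum principle is always applied with $\hat F$ in place of $F$.

\begin{lem}\label{lem:compact}
Suppose $B_t(x,r)$ is relatively compact for every $t\in[t_1,t_2]$, and let $r'<r$. Then $\min\{d_t(x,\cdot),r'\}$ is continuous on $M\times[t_1,t_2]$, and the set $\{(y,t)\mid d_t(x,y)\le r'\}$ is compact.
\end{lem}

\begin{proof}
Fix $t_*$ and $r'<r''<r'''<r$. As $t\to t_*$, the metrics $g(t)$ converge uniformly to $g(t_*)$ on the compact closure of $B_{t_*}(x,r''')$. Hence, for $t$ near $t_*$, every curve from $x$ of $g(t)$-length at most $r''$ stays in this set. Both assertions follow.
\end{proof}

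Fix a smooth convex function $\zeta$ on $[0,\infty)$ with $\zeta=2$ on $[0,1]$ and $\zeta(s)=s$ for $s\ge3$. Then $0\le\zeta'\le1$, $s\le\zeta\le s+2$ and $\zeta-s\zeta'\ge0$.

\begin{lem}\label{lem:distance}
There is a constant $C_n$ with the following property. Let $r=r(t)>0$ be smooth and nondecreasing. Suppose that, at some time $t>0$, we have $\Ric\le(n-1)r^{-2}$ on $B_t(x,r)$, and that $y$ lies in a relatively compact ball centered at $x$. Then, at $(y,t)$ and in the barrier sense,
\[
\square\big[r\,\zeta(d_t(x,\cdot)/r)\big]\ge-C_n/r.
\]
\end{lem}

\begin{proof}
If $d_t(x,y)<r$, the function equals $2r$ nearby. Otherwise, \cite[Lemma 8.3(a)]{Per02} gives $\square d_t(x,\cdot)\ge-\frac53(n-1)/r$. The barrier is the $g(t)$-length of a family of curves obtained by varying a minimizing geodesic from $x$ to $y$. Now apply the chain rule. The term containing $r'$ is $r'(\zeta-s\zeta')\ge0$.
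\end{proof}

\subsection*{Local entropy}

For an open set $\Omega\subset M$ and $\tau>0$, let
\[
\WW(\psi,g,\tau)=\int\Big[\tau\big(4|\na\psi|^2+\scal\psi^2\big)-\psi^2\log\psi^2\Big]\dd V_g-n-\frac n2\log(4\pi\tau).
\]
As in \cite{Wan18}, $\bmu(\Omega,g,\tau)$ is the infimum of $\WW(\psi,g,\tau)$ over Lipschitz functions $\psi$ with compact support in $\Omega$ and $\int\psi^2=1$. We set $\bnu(\Omega,g,\tau)=\inf_{0<s\le\tau}\bmu(\Omega,g,s)$. Volume forms are omitted when no confusion can arise.

For a smooth positive function $v=(4\pi\tau)^{-n/2}e^{-f}$, we use the notation
\[
w_0=\tau\big(2\Delta f-|\na f|^2+\scal\big)+f-n,\qquad S=\Ric+\na^2f-\frac g{2\tau}.
\]
If $\eta$ is a compactly supported Lipschitz function and $m=\int\eta^2v>0$, then an integration by parts gives
\begin{equation}\label{eq:cutoff}
\WW\big(\eta\sqrt{v/m},g,\tau\big)=\frac1m\int\Big(\eta^2w_0+4\tau|\na\eta|^2-\eta^2\log\eta^2\Big)v+\log m.
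\end{equation}
If $\square^*v=0$ on a Ricci flow and $\partial_t\tau=-1$, then Perelman's identity \cite[Proposition 9.1]{Per02} reads
\begin{equation}\label{eq:perelman}
\square^*(w_0v)=-2\tau|S|^2v.
\end{equation}

The next two lemmas are standard; compare \cite[Sections 4 and 10]{Per02}. Here $\omega_n$ is the volume of the Euclidean unit ball.

\begin{lem}\label{lem:iso}
Let $k\ge0$ and $0\le\delta<1$. Suppose that $\scal\ge-k$ on $\Omega$, and that $|\partial D|^n\ge(1-\delta)n^n\omega_n|D|^{n-1}$ for every smooth domain $D\Subset\Omega$. Then $\bmu(\Omega,g,\tau)\ge\log(1-\delta)-k\tau$.
\end{lem}

\begin{proof}
The Euclidean symmetrization $\psi^*$ of $|\psi|$ satisfies $\int|\na\psi|^2\ge(1-\delta)^{2/n}\int|\na\psi^*|^2$. Apply the Euclidean logarithmic Sobolev inequality to $\psi^*$ with parameter $(1-\delta)^{2/n}\tau$.
\end{proof}

\begin{lem}\label{lem:volume}
Suppose that $B=B(x,s)$ is relatively compact, that $|\Rm|\le s^{-2}$ on $B$, and that $\bmu(B,g,s^2)\ge-Y$. Then $|B|\ge c(n,Y)s^n$.
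\end{lem}

\begin{proof}
Let $\psi$ be the $L^2$-normalization of $(s/2-d(x,\cdot))_+$. Volume comparison gives $s^2\int|\na\psi|^2\le C(n)$, and Jensen's inequality gives $-\int\psi^2\log\psi^2\le\log|B|$.
\end{proof}

\subsection*{Flows with curvature bounds}

The following two results are used only in Section \ref{sec:unique}.

\begin{thm}[{\cite[Theorem 3.1]{Che09}}]\label{thm:chen}
Let $\XX$ be complete. If $|\Rm|\le r^{-2}$ on $B_0(x,r)$ at time $0$, and $|\Rm|\le1/t$ on $B_t(x,r)$ for all $t\in(0,T]$, then $|\Rm|(x,t)\le C(n)r^{-2}$ for all $t\in[0,T]$.
\end{thm}

\begin{thm}[\cite{Ham82,CZ06}]\label{thm:chenzhu}
Two complete Ricci flows on $M\times[0,T]$ with bounded curvature and the same initial metric coincide.
\end{thm}

\section{Spacetime distance and position functions}\label{sec:position}

\begin{defn}\label{def:position}
A continuous function $\Phi:M\times[0,T]\to[0,\infty)$ is an \textbf{$r$-position function} if
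\begin{enumerate}
\item $\Phi(\cdot,t)$ is $1$-Lipschitz with respect to $g(t)$ for every $t$;
\item the set $\{\Phi\le r\}$ is compact;
\item $\square\Phi\ge0$ in the barrier sense at each point with $\Phi<r$ and $t>0$.
\end{enumerate}
We write $\Omega_t(s):=\{x\in M\mid\Phi(x,t)<s\}$.
\end{defn}

\begin{lem}\label{lem:rho}
If $\XX$ is complete and $x_0\in M$, then there is a function $\rho\ge d_t(x_0,\cdot)$ which is an $r$-position function for every $r>0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:compact}, there is $r_0>0$ such that $\Ric\le(n-1)r_0^{-2}$ on $B_t(x_0,r_0)$ for all $t$. By Lemmas \ref{lem:compact} and \ref{lem:distance}, we can take $\rho=r_0\zeta(d_t(x_0,\cdot)/r_0)+C_nt/r_0$.
\end{proof}

The constant $r_0$ is not controlled, so we use $\rho$ only qualitatively. Part (a) of the next proposition is the non-explosion theorem of Kuwada and Philipowski \cite{KP11}. Part (b) is the dual form of the $W_1$-monotonicity. We include the short proofs.

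\begin{prop}\label{prop:heat}
Let $\XX$ be complete.
\begin{enumerate}
\item Each $\nu_{x^*;s}$ is a probability measure with finite first moment.
\item If $\phi$ is bounded and $1$-Lipschitz for $g(0)$, then $P\phi(\cdot,t)$ is $1$-Lipschitz for $g(t)$.
\item The function $x\mapsto d^0_{W_1}(\delta_{x_0},\nu_{x,t;0})$ is $1$-Lipschitz for $g(t)$. In particular, $B^*_t(x_0^*,r)$ is open.
\end{enumerate}
\end{prop}

\begin{proof}
(a): We may take $s=0$. Let $u$ be a bounded solution of the heat equation with $u\le\lambda\rho$ at $t=0$, where $\lambda\ge0$. For $\lambda'>\lambda$ and $\delta>0$, the function $u-\lambda'\rho-\delta t$ tends to $-\infty$ at infinity and has no positive maximum. Thus $u\le\lambda\rho$ at all times. Taking $u=1-P1$ and $\lambda=0$ gives $P1=1$. Taking $u=P\min\{d_0(x_0,\cdot),j\}$ and $\lambda=1$, and letting $j\to\infty$, shows that the first moment is at most $\rho(x^*)$.

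(b): By uniform approximation, we may assume that $\phi$ is smooth with $|\na\phi|\le1$. Set $u=P\phi$ and $\eta=\eta_0(\rho/L)$, where $\eta_0$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Computing with a barrier for $\rho$, we have $|\na\eta|\le C/L$ and $\square\eta^2\le C/L^2$. Since $\square|\na u|^2=-2|\na^2u|^2$,
\[
\square\big(\eta^2|\na u|^2\big)\le CL^{-2}|\na u|^2-2\eta^2|\na^2u|^2+8\eta|\na\eta||\na u||\na^2u|\le C'L^{-2}|\na u|^2.
\]
As $\square u^2=-2|\na u|^2$, the function $\eta^2|\na u|^2+C'L^{-2}u^2$ is a subsolution on the compact set $\{\rho\le2L\}$. It is therefore at most $1+C'L^{-2}\sup\phi^2$. Let $L\to\infty$.

(c): This function is finite by (a), and it is the increasing limit of $P\min\{d_0(x_0,\cdot),j\}(\cdot,t)$.
\end{proof}

We do not know that $d^*$-balls are relatively compact. However, a small multiple of $\rho$ turns them into sublevel sets of position functions.

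\begin{cor}\label{cor:approx}
Let $\XX$ be complete, $0<s\le r$, and let $E\subset B^*(x_0^*,s)$ be compact. Then there is an $r$-position function $\Phi$ with $\Omega_0(r)\subset B_0(x_0,r)$ and $\Phi<s$ on $E$.
\end{cor}

\begin{proof}
Let $u=P\min\{d_0(x_0,\cdot),r\}$ and $\Phi=(1-\lambda)u+\lambda\rho$, where $0<\lambda<1$. This is an $r$-position function by Lemma \ref{lem:rho} and Proposition \ref{prop:heat}. Moreover, $\Phi(\cdot,0)\ge\min\{d_0(x_0,\cdot),r\}$. Since $u\le d^*(x_0^*,\cdot)<s$ on $E$, it suffices to take $\lambda$ small.
\end{proof}

Next, we show that a position function cannot grow quickly backward in time where the curvature is bounded.

\begin{lem}\label{lem:worldline}
Let $\Phi$ be an $r$-position function and $0<t_1<t_2\le T$. Suppose that $B_t(x,4s)\subset\Omega_t(r)$ and $|\Rm|\le s^{-2}$ on $B_t(x,s)$ for all $t\in[t_1,t_2]$. Then
\[
\Phi(x,t_1)\le\Phi(x,t_2)+8s+4C_n(t_2-t_1)/s.
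\]
\end{lem}

\begin{proof}
On the compact set $\{(y,t)\mid d_t(x,y)\le3s,\ t_1\le t\le t_2\}$, consider
\[
G=\Phi+4s\,\zeta(d_t(x,\cdot)/s)+4C_n(t-t_1)/s.
\]
By Lemma \ref{lem:distance}, $\square G\ge0$. If $d_t(x,y)=3s$, then $G(y,t)-G(x,t)\ge-3s+12s-8s>0$. Hence the minimum of $G$ is attained at time $t_1$. At this time, $G\ge\Phi+d_{t_1}(x,\cdot)\ge\Phi(x,t_1)$. Evaluating $G$ at $(x,t_2)$ gives the claim.
\end{proof}

\section{Entropy and Harnack estimates}\label{sec:entropy}

We begin with the computation on which the paper rests. Let $U$ be a smooth function, and let $v=(4\pi\tau)^{-n/2}e^{-f}$ be a positive solution of
\begin{equation}\label{eq:killed}
\square^*v+Uv=0,
\end{equation}
where $\partial_t\tau=-1$. Define
\[
w:=w_0+\tau U,\qquad\DD:=-\partial_t-\Delta+2\langle\na f,\na\,\cdot\,\rangle.
\]
For any smooth function $q$, we have $(\square^*+U)(qv)=v\,\DD q$.

\begin{lem}\label{lem:key}
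On a Ricci flow, $\DD w=-2\tau|S|^2+2U-\tau\,\square U$.
\end{lem}

\begin{proof}
Equation \eqref{eq:killed} says that
\[
-\partial_tf=\Delta f-|\na f|^2+\scal-\frac n{2\tau}+U.
\]
When $U=0$, the identity \eqref{eq:perelman} is the local formula $\DD w_0=-2\tau|S|^2$. The extra term $U$ in $-\partial_tf$ adds $\tau(2\Delta U-2\langle\na f,\na U\rangle)+U$ to $-\partial_tw_0$, and changes nothing else. Therefore,
\begin{align*}
\DD w_0&=-2\tau|S|^2+U+\tau\big(2\Delta U-2\langle\na f,\na U\rangle\big),\\
\DD(\tau U)&=U+\tau\big(-\partial_tU-\Delta U+2\langle\na f,\na U\rangle\big).
\end{align*}
Add these two equations.
\end{proof}

\subsection*{The absorbing potential}

Let $\Phi$ be a $1$-position function on $M\times[0,b]$, where $0<b<1$. Let $X\subset M$ be the projection of the compact set $\{\Phi\le1\}$. Choose a compact connected smooth domain $M'\subset M$ whose interior contains $X$. We embed $M'$ in a closed connected $n$-manifold $N$, for instance by doubling a slightly larger domain, and extend $g(t)$ to a smooth family of metrics on $N$. This family need not be a Ricci flow outside $M'$. On $N$, the symbol $\square^*$ denotes the formal adjoint $-\partial_t-\Delta-\frac12\mathrm{tr}\,\partial_tg$ of $\square$, which agrees with the previous operator on $M'$.

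Fix smooth functions $\chi,\sigma,U_0:N\to[0,1]$ such that:
\begin{itemize}
\item $\chi$ is supported in the interior of $M'$, and $\chi=1$ near $X$;
\item $\sigma=0$ on $X$, and $\sigma=1$ on $Y:=\operatorname{supp}\na\chi$;
\item $U_0=0$ on $\{\Phi(\cdot,0)\le3/5\}$, and $U_0=1$ outside $\Omega_0(7/10)$.
\end{itemize}
For $k\ge1$, let $U$ be the solution on $N\times[0,b]$ of
\begin{equation}\label{eq:U}
\square U=-\tfrac12U^2+k\sigma,\qquad U(\cdot,0)=U_0.
\end{equation}
It exists and is smooth, since the maximum principle gives $0\le U\le1+\sqrt{2k}$.

\begin{lem}\label{lem:barrier}
There is a universal constant $C_0\ge1$ such that $U\le C_0t$ on $\{\Phi\le1/2\}$, for every $k$.
\end{lem}

\begin{proof}
Let $\theta$ be a smooth nondecreasing function on $[0,1)$ with $\theta=0$ on $[0,1/2]$, $\theta\ge1$ on $[3/5,1)$, and $\theta(s)=20(1-s)^{-2}$ near $1$. Choose $C_0\ge1$ with $\theta''\le\frac12\theta^2+C_0$. For $\lambda>0$, consider
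\[
F=U-\theta(\Phi)-C_0t-\lambda(1+t)\qquad\text{on }\{\Phi<1\}.
\]
This function is negative at $t=0$, and $\{F\ge0\}$ is compact. If this set is not empty, take a point of it with least time. At this point $F=0$, so $U\ge\theta(\Phi)$, and $\sigma=0$. Using a barrier $\hat\Phi$, we obtain
\[
0\le-\tfrac12U^2-\theta'\,\square\hat\Phi+\theta''|\na\hat\Phi|^2-C_0-\lambda\le-\lambda,
\]
which is absurd. Thus $F<0$. Let $\lambda\to0$.
\end{proof}

Let $0<\tau_0\le1-b$ and $\tau=\tau_0+b-t$, so that $\tau\le1$. Given a smooth positive function $v_b$ on $N$ with $\int_Nv_b\,\dd V_{g(b)}=1$, let $v>0$ solve \eqref{eq:killed} on $N\times[0,b]$ with $v(\cdot,b)=v_b$. Set
\[
\kappa:=\int_NUv_b\,\dd V_{g(b)}.
\]
For any smooth $q$, we have $\frac{\dd}{\dd t}\int_Nqv=\int_N(\square q+Uq)v$. Taking $q=U$ gives, for every $t$,
\begin{equation}\label{eq:budget}
\int_NUv\,\dd V_{g(t)}+\int_t^b\!\!\int_N\big(\tfrac12U^2+k\sigma\big)v=\kappa.
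\end{equation}
Taking $q=1$ and using \eqref{eq:budget}, we get
\begin{equation}\label{eq:mass}
1-\kappa\le\int_Nv\,\dd V_{g(t)}\le1.
\end{equation}

\begin{prop}\label{prop:harnack}
Let $a\in\R$. There is a constant $A$, independent of $k$, $\tau_0$ and $v_b$, such that if $\kappa\le1$, then for every $t\in[0,b]$,
\[
\int_X(w-a)_+v\,\dd V_{g(t)}\le\int_N(w-a)_+v_b\,\dd V_{g(b)}+3\kappa+Ak^{-1/2}.
\]
\end{prop}

\begin{proof}
The constant $A$ may depend on $a$, $\chi$ and the family $(N,g(t))$, and may change from line to line. Let $\beta$ be a smooth convex function on $\R$ with $\beta=0$ on $(-\infty,0]$ and $\beta'\le1$. Then $0\le\beta(s)\le s\beta'(s)$. Below, $\beta$ and $\beta'$ are evaluated at $w-a$. By Lemma \ref{lem:key} and \eqref{eq:U}, we have on $M'$
\[
\DD\beta\le\beta'\,\DD w\le-2\tau\beta'|S|^2+2U+\tfrac12U^2.
\]
Since $|\Delta\chi^4|\le A\chi^2\mathbf 1_Y$, it follows that
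\begin{align}
-\frac{\dd}{\dd t}\int_N\chi^4\beta v&=\int_N\Big(\chi^4(\DD\beta-U\beta)+\beta\,\Delta\chi^4\Big)v\notag\\
&\le\int_N\big(2U+\tfrac12U^2\big)v+\int_Y\beta'\Big(A\chi^2(w-a)_+-2\tau\chi^4|S|^2\Big)v.\label{eq:evol}
\end{align}
The definitions of $w$ and $S$ give
\[
w=2\tau\operatorname{tr}S-\tau\scal-\tau|\na f|^2+\tau U+f.
\]
We drop the gradient term, and use $f=-\log v-\frac n2\log(4\pi\tau)$, $\tau\ge b-t$ and $\log(1/v)\le v^{-1/2}$. On $Y$, this yields
\[
(w-a)_+\le2\sqrt n\,\tau|S|+A\big(1+|\log(b-t)|+U+v^{-1/2}\big).
\]
By Young's inequality, the term with $|S|$ is absorbed by $2\tau\chi^4|S|^2$, at the cost of a constant. Hence the last integral in \eqref{eq:evol} is at most
\begin{equation}\label{eq:error}
A\int_Y\Big(\big(1+|\log(b-t)|\big)v+Uv+\sqrt v\Big).
\end{equation}
By \eqref{eq:budget} and \eqref{eq:mass},
\[
\int_0^b\!\!\int_Yv\le\frac1k,\qquad\int_0^b\!\!\int_NU^2v\le2,\qquad\int_0^b\!\!\int_N\big(1+|\log(b-t)|\big)^2v\le A.
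\]
The Cauchy--Schwarz inequality now shows that the time integral of \eqref{eq:error} is at most $Ak^{-1/2}$. Also by \eqref{eq:budget}, $\int_0^b\int_N(2U+\frac12U^2)v\le3\kappa$. Integrate \eqref{eq:evol} over $[t,b]$ and let $\beta(s)\to s_+$.
\end{proof}

\subsection*{Monotonicity of the local entropy}

\begin{thm}\label{thm:local}
Let $C_1=500C_0$, and let $\Phi$ be an $r$-position function on a Ricci flow over $[0,b]$. If $\tau_0>0$ and $r^2\ge\max\{C_1b,\tau_0+b\}$, then
\[
\bmu\big(\Omega_b(r/2),g(b),\tau_0\big)\ge\bmu\big(\Omega_0(r),g(0),\tau_0+b\big)-C_1br^{-2}.
\]
\end{thm}

\begin{proof}
By parabolic rescaling, we may assume $r=1$. Let $\psi$ be a test function with compact support in $\Omega_b(1/2)$ and $\int\psi^2\,\dd V_{g(b)}=1$. Set
\[
a:=\WW(\psi,g(b),\tau_0)+C_0b.
\]
Fix $k$ so large that $Ak^{-1/2}\le C_0b$ in Proposition \ref{prop:harnack}.

We first choose $v_b$. Let $\xi:N\to[0,1]$ be smooth, with $\xi=0$ on $\operatorname{supp}\psi$ and $\xi=1$ outside $\Omega_b(1/2)$. For $j\ge1$, minimize
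\[
\WW(\phi,g(b),\tau_0)+\int_N\big(\tau_0U(\cdot,b)+j\xi\big)\phi^2\,\dd V_{g(b)}
\]
over $\phi\in W^{1,2}(N)$ with $\int\phi^2=1$. On a closed connected manifold, such a functional with a smooth potential has a smooth positive minimizer $\phi_j$ \cite{Rot81}. Let $a_j$ be the minimum. Testing with $\psi$ and using Lemma \ref{lem:barrier}, we get $a_j\le a$. For $v_b=\phi_j^2$, the Euler--Lagrange equation is $w+j\xi=a_j$. Therefore,
\[
w(\cdot,b)\le a\quad\text{on }N.
\]
Moreover, $j\int\xi v_b\le a-\bmu(N,g(b),\tau_0)<\infty$. Using Lemma \ref{lem:barrier} again, we can fix $j$ so large that
\[
\kappa\le C_0b+\sup U\int_N\xi v_b\le2C_0b\le\tfrac14.
\]
Proposition \ref{prop:harnack} then gives
\begin{equation}\label{eq:small}
\int_X(w-a)_+v\,\dd V_{g(0)}\le7C_0b.
\end{equation}

Next, we cut off at time $0$. Let $\eta=\min\{1,(\frac92-5\Phi(\cdot,0))_+\}$. This function has compact support in $\Omega_0(1)\subset X$, and $|\na\eta|\le5$. Since $U_0=1$ on $\{\eta<1\}$, the identity \eqref{eq:budget} gives $\int_{\{\eta<1\}}v\,\dd V_{g(0)}\le\kappa$. With \eqref{eq:mass}, this shows that $m=\int\eta^2v\,\dd V_{g(0)}$ lies in $[1/2,1]$. The function $4\tau|\na\eta|^2-\eta^2\log\eta^2$ is at most $101$, and it vanishes almost everywhere on $\{\eta=1\}$. Since $w_0\le w$, we obtain from \eqref{eq:cutoff} and \eqref{eq:small}
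\[
\bmu\big(\Omega_0(1),g(0),\tau_0+b\big)\le a+2\big(7C_0b+101\kappa\big)\le\WW(\psi,g(b),\tau_0)+C_1b.
\]
Take the infimum over $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Fix a compactly supported test function $\psi$ at time $t$. For (a), apply Theorem \ref{thm:local} with $\Phi=\rho$ and let $r\to\infty$. For (b), apply it to the position function given by Corollary \ref{cor:approx} for $E=\operatorname{supp}\psi\times\{t\}$ and $s=r/2$.
\end{proof}

\subsection*{The pointwise inequality}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
For large $r$, we rescale the flow by $r^{-1}$ and carry out the above construction for $\Phi=\rho/r$, with $a=0$. In the rescaled flow, Lemma \ref{lem:barrier} bounds $U$ at the pole by $C_0br^{-2}$. Fix $k$ with $Ak^{-1/2}\le1/r$.

Let $q$ be a smooth function on $N$, positive away from $x$, which near $x$ equals one quarter of the squared distance from $x$ at the final time. Take the final data $c(4\pi\tau_0)^{-n/2}e^{-q/\tau_0}$, where $c$ normalizes the mass. Then $c\to1$ as $\tau_0\to0$, and at the final time
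\[
w=2\Delta q-n-\tau_0^{-1}\big(|\na q|^2-q\big)+\tau_0(\scal+U)-\log c.
\]
Near $x$, we have $|\na q|^2=q$ and $2\Delta q-n=O(q)$. Away from $x$, the final data are exponentially small. Hence $\int_N|w|v\to0$ at the final time as $\tau_0\to0$, and $\kappa$ tends to the value of $U$ at the pole.

We choose $\tau_0$ sufficiently small, depending on $r$, and undo the rescaling. Note that $w$ and $v\,\dd V$ are scale invariant. Along a sequence $r_i\to\infty$, we obtain functions $U_i,v_i,w_i$, defined on sets that exhaust $M\times[0,b]$, with the following properties.
\begin{itemize}
\item The parameters $\tau_{0,i}$ tend to $0$, and $v_i\,\dd V_{g(b)}\to\delta_x$.
\item On each compact set and for large $i$, we have $0\le U_i\le C_0br_i^{-4}$, $\square U_i=-\frac12U_i^2$ and $U_i(\cdot,0)=0$. Hence $U_i\to0$ in $C^\infty_{\rm loc}$.
\item For every compact $D\subset M$ and every $t$, $\int_D(w_i)_+v_i\,\dd V_{g(t)}\to0$, by Proposition \ref{prop:harnack}.
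\end{itemize}
The positive solutions $v_i$ have mass at most $1$. By interior parabolic estimates, a subsequence converges in $C^\infty_{\rm loc}(M\times[0,b))$ to a function $v_\infty$ of mass at most $1$ at each time. If $K_D$ is the Dirichlet heat kernel of a smooth domain $D\Subset M$ containing $x$, the comparison principle gives
\[
v_i(\cdot,t)\ge e^{-b\sup_{D\times[0,b]}U_i}\int_DK_D(y,b;\cdot,t)\,v_i(y,b)\,\dd V_{g(b)}(y).
\]
Letting $i\to\infty$ and then exhausting $M$, we get $v_\infty\ge K(x,b;\cdot,\cdot)$. The kernel has mass $1$ by Proposition \ref{prop:heat}, so equality holds. Thus $w_i$ converges locally uniformly to the quantity $w_0$ of the kernel, and $(w_0)_+=0$.
\end{proof}

\section{Pseudolocality}\label{sec:pseudo}

We first record the rigidity statement that will be applied to blow-up limits.

\begin{lem}\label{lem:rigid}
Let $\{M^n,(g(t))_{t\in[-b,0]}\}$ be a complete Ricci flow with bounded curvature. If $\bmu(M,g(t),|t|)\ge0$ for all $t\in[-b,0)$, then the flow is flat.
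\end{lem}

\begin{proof}
Let $v=K(x,0;\cdot,t)$ and $\tau=-t$. By Theorem \ref{thm:harnack}, $w_0\le0$. Apply \eqref{eq:cutoff} with $\eta=\min\{1,(L-d_t(x,\cdot))_+\}$ and let $L\to\infty$. Since $v$ has mass $1$, we get $\int w_0v\ge0$. Hence $w_0\equiv0$, and $S\equiv0$ by \eqref{eq:perelman}. It follows that $\partial_t(g/\tau)=\mathcal L_{\na f}(g/\tau)$.

On compact subintervals of $[-b,0)$, the Hessian $\na^2f=g/2\tau-\Ric$ is bounded. So $\na f$ grows at most linearly and generates diffeomorphisms. The metrics $g(t)/\tau$ are therefore mutually isometric, and $\tau\sup_M|\Rm|$ is constant. Letting $\tau\to0$, we see that this constant is zero.
\end{proof}

\begin{thm}\label{thm:position}
For every $\alpha\in(0,1]$ there is $\ep_0=\ep_0(n,\alpha)>0$ with the following property. Let $\Phi$ be an $r$-position function on a Ricci flow over $[0,T]$. If $T\le\ep_0^2r^2$ and $\bnu(\Omega_0(r),g(0),2T)\ge-\ep_0$, then $|\Rm|\le\alpha/t$ at every point with $\Phi\le r/4$ and $t>0$.
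\end{thm}

\begin{proof}
Suppose that there are counterexamples with constants $\ep\to0$ in place of $\ep_0$. We suppress the index of the sequence, and set $\Lambda=\sqrt\alpha/(10\ep)\to\infty$. By Theorem \ref{thm:local}, for small $\ep$,
\begin{equation}\label{eq:slices}
\bmu\big(\Omega_t(r/2),g(t),\tau\big)\ge-\ep-C_1\ep^2\qquad\text{for all }t,\tau\in(0,T].
\end{equation}

\textbf{Step 1.} Call a point bad if $|\Rm|>\alpha/t$ there. Start with a bad point $(x_1,t_1)$ at which $\Phi\le r/4$. Given a bad point $(x_j,t_j)$ with $Q_j=|\Rm|(x_j,t_j)$, we look for a point with
\[
t_j/2\le t\le t_j,\qquad\Phi\le\Phi(x_j,t_j)+\Lambda Q_j^{-1/2},\qquad|\Rm|>4Q_j.
\]
Any such point is bad, and we call it $(x_{j+1},t_{j+1})$. Since $Q_1^{-1/2}<\ep r/\sqrt\alpha$, we have for every $j$
\[
\Phi(x_j,t_j)+\Lambda Q_j^{-1/2}\le r/4+2\Lambda Q_1^{-1/2}\le9r/20.
\]
The curvature is bounded on the compact set $\{\Phi\le r\}$, so the process ends at some bad point $(\bar x,\bar t)$.

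We rescale the flow and $\Phi$ so that $|\Rm|(\bar x,\bar t)=1$, and translate $\bar t$ to $0$. Write $\bar\Phi=\Phi(\bar x,0)$. Then $|\Rm|\le4$ on the compact set
\[
E=\{(y,t)\mid-\alpha/2\le t\le0,\ \Phi(y,t)\le\bar\Phi+\Lambda\}.
\]
Each slice of $E$ lies in the set to which \eqref{eq:slices} applies, and the rescaled range of $\tau$ contains $(0,\alpha]$.

\textbf{Step 2.} We claim that $B_t(\bar x,\Lambda/2)\times\{t\}\subset E$ for all $t\in[-\alpha/2,0]$, if $\Lambda$ is large. Let $t'\in[-\alpha/2,0)$ be the least time such that $\Phi(\bar x,t)\le\bar\Phi+\Lambda/2$ on $[t',0]$. The inclusion holds on $[t',0]$, because $\Phi$ is $1$-Lipschitz. Lemma \ref{lem:worldline} with $s=1/2$ gives
\[
\Phi(\bar x,t')\le\bar\Phi+4+4C_n<\bar\Phi+\Lambda/2.
\]
Hence $t'=-\alpha/2$, as claimed.

\textbf{Step 3.} By Step 2 and the usual distortion estimate for lengths, the ball $B_0(\bar x,c(n)\Lambda)$ is relatively compact, and its product with $[-\alpha/2,0]$ lies in $E$. Lemma \ref{lem:volume} with $s=\sqrt\alpha/2$, together with \eqref{eq:slices}, bounds $|B_0(\bar x,s)|$ from below. By \cite{CGT82}, the injectivity radius at $(\bar x,0)$ is bounded from below as well.

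By Shi's local estimates and Hamilton's compactness theorem \cite{Ham95}, a subsequence converges smoothly to a complete Ricci flow $(M_\infty,g_\infty(t))$, $t\in(-\alpha/2,0]$. It has $|\Rm|\le4$ everywhere, and $|\Rm|=1$ at the base point. Any compactly supported test function on the limit can be transplanted to the approximating flows. So \eqref{eq:slices} gives $\bmu(M_\infty,g_\infty(t),\tau)\ge0$ for all $t$ and all $\tau\le\alpha$. Lemma \ref{lem:rigid} on $[-\alpha/4,0]$ shows that the limit is flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pseudo}]
We may assume $\alpha\le1/2$. Take $\ep\le\ep_0(n,\alpha)/2$ so small that $(2+2C_n)\ep\le1/40$.

(a): Given $x^*\in B^*(x_0^*,r/4)$, apply Theorem \ref{thm:position} to the position function given by Corollary \ref{cor:approx} for $E=\{x^*\}$ and $s=r/4$.

(b): Let $T'\le T$ be the largest time such that $|\Rm|\le1/t$ on $B_t(x_0,\sqrt t)$ for all $t\in(0,T']$. By smoothness and Lemma \ref{lem:compact}, $T'$ is well defined and positive. On $M\times[0,T']$, set
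\[
\Phi=\min\Big\{\sqrt t\,\zeta\big(d_t(x_0,\cdot)/\sqrt t\big)+2C_n\sqrt t,\ 3r/4\Big\},
\]
where the first entry means $d_0(x_0,\cdot)$ at $t=0$. By Lemmas \ref{lem:compact} and \ref{lem:distance}, $\Phi$ is an $(r/2)$-position function. It satisfies $\Omega_0(r/2)\subset B_0(x_0,r)$ and $\Phi\le d_t(x_0,\cdot)+r/40$. Theorem \ref{thm:position} therefore gives
\[
|\Rm|\le\alpha/t\quad\text{on }B_t(x_0,r/10)\quad\text{for }t\in(0,T'].
\]
Since $\alpha<1$ and $2\sqrt{T'}<r/10$, the condition that defines $T'$ holds with room to spare at time $T'$. By continuity, $T'=T$.
\end{proof}

\section{Application: strong uniqueness}\label{sec:unique}

We first deduce Perelman's second pseudolocality theorem \cite[Theorem 10.3]{Per02} for complete flows.

\begin{cor}\label{cor:second}
For every $v_0>0$ there is $c=c(n,v_0)\in(0,1)$ with the following property. Let $\XX$ be complete, and suppose that at time $0$ we have $|\Rm|\le r^{-2}$ on $B_0(x,r)$ and $|B_0(x,r)|\ge v_0r^n$. Then $|\Rm|(x,t)\le(cr)^{-2}$ for all $t\le\min\{T,(cr)^2\}$.
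\end{cor}

\begin{proof}
By \cite{CGT82}, the injectivity radius at $x$ is at least $c'(n,v_0)r$. If $r'/r$ is small in terms of $n$ and $v_0$, then $g(0)$ is as close as we like to the Euclidean metric in normal coordinates on $B_0(x,r')$. By Lemma \ref{lem:iso}, Theorem \ref{thm:pseudo}(b) applies with $\alpha=1$. It gives $|\Rm|\le1/t$ on $B_t(x,r'/10)$ for $t\le\ep^2r'^2$. Now apply Theorem \ref{thm:chen}.
\end{proof}

If the injectivity radius is positive, this already bounds the curvature for a short time. Under the weaker condition \eqref{eq:inj}, we iterate.

\begin{prop}\label{prop:persist}
There is $T_n>0$ with the following property. Let $\XX$ be a complete Ricci flow with $T\le T_n$. Suppose that $|\Rm|\le1$ at time $0$, and that $(M,g(0))$ itself satisfies \eqref{eq:inj}. Then $|\Rm|\le3$ on $M\times[0,T]$.
\end{prop}

\begin{proof}
Let $u=|\Rm|$, so that $\square u\le c_nu^2$ wherever $u>0$. Choose $T_n$ with $16c_nT_n\le1$ and $e^{3(n-1)T_n}\le2$. Set
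\[
\iota=\min\Big\{\inf_{B_0(p,L)}\inj_{g(0)},\ L^{-1/2}\Big\},
\]
and let $L\to\infty$ along a sequence for which $\iota L/\log L\to\infty$. Let $s=c\iota/2$, where $c$ is given by Corollary \ref{cor:second} for a dimensional constant $v_0$ specified below. Put $m=6s\log(1/s)$ and $J=\lceil T/s^2\rceil$. For $0\le j\le J$, define
\[
t_j=\min\{js^2,T\},\qquad\ell_j=L-j(\iota+2e^nm),\qquad a_j=1+j(16c_ns^2+s^3).
\]
For large $L$, we have $a_J\le3$. Also $\ell_J\ge L/2$, because $J(\iota+2e^nm)\le C(n)\iota^{-1}\log L=o(L)$. It therefore suffices to prove by induction that
\begin{equation}\label{eq:induction}
u\le a_j\quad\text{on }B_0(p,\ell_j)\times[0,t_j].
\end{equation}

This holds for $j=0$. Assume it for some $j<J$. On $B_0(p,\ell_j)$, lengths for $g(0)$ and $g(t_j)$ differ by a factor of at most $2$. Thus, for $y\in B_0(p,\ell_j-\iota)$,
\[
B_0(y,\iota/4)\subset B_{t_j}(y,\iota/2)\subset B_0(p,\ell_j).
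\]
By the choice of $\iota$, the middle ball has $g(t_j)$-volume at least $v_0(\iota/2)^n$ for some $v_0=v_0(n)>0$. Corollary \ref{cor:second}, applied at time $t_j$ with $r=\iota/2$, gives
\begin{equation}\label{eq:rough}
u\le s^{-2}\quad\text{on }B_0(p,\ell_j-\iota)\times[t_j,t_{j+1}].
\end{equation}

Fix $x\in B_0(p,\ell_{j+1})$. In the region \eqref{eq:rough}, lengths change by a further factor of at most $e^{n-1}$. So this region contains the compact set $D=\{(y,t)\mid d_t(x,y)\le m,\ t_j\le t\le t_{j+1}\}$. On $D$, consider
\[
F=u-a_j-16c_n(t-t_j),\qquad G=s^{-2}\exp\Big(\zeta\big(d_t(x,\cdot)/s\big)-\frac ms+C\,\frac{t-t_j}{s^2}\Big),
\]
where $C=C_n+2c_n+2$. For large $L$, we have $a_j+16c_n(t-t_j)\le4$, and hence $u^2\le16+2uF_+$. Wherever $F>0$, it follows that
\[
\square F\le2c_ns^{-2}F.
\]
By Lemma \ref{lem:distance}, $\square G\ge(2c_n+1)s^{-2}G$. Moreover, $F\le0<G$ at time $t_j$, and $F<s^{-2}\le G$ where $d_t(x,\cdot)=m$. The maximum principle gives $F\le G$ on $D$. At $x$, we have $G\le e^{2+C}s^4\le s^3$ for large $L$. Thus $u(x,t)\le a_{j+1}$ on $[t_j,t_{j+1}]$, which is \eqref{eq:induction} for $j+1$.
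\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
After lifting both flows to the universal cover, we may assume that $M=\widetilde M$. Let $t_0$ be the supremum of the times up to which $g$ and $\bar g$ agree, and suppose that $t_0<\min\{T,\bar T\}$.

The metric $g(t_0)=\bar g(t_0)$ has bounded curvature and is uniformly equivalent to $g_0$. If $\inj_{g_0}(x)\ge\iota$ with $\iota\le1$, then the $g(t_0)$-ball of radius $\iota$ at $x$ has volume at least $c\iota^n$. By \cite{CGT82}, $\inj_{g(t_0)}(x)\ge c'\iota$. Here $c$ and $c'$ are independent of $x$ and $\iota$. Hence $g(t_0)$ also satisfies \eqref{eq:inj}.

After a rescaling, Proposition \ref{prop:persist} shows that $g$ has bounded curvature on $[t_0,t_0+\delta]$ for some $\delta>0$. By Theorem \ref{thm:chenzhu}, $g=\bar g$ slightly beyond $t_0$. This contradicts the choice of $t_0$.
\end{proof}

Corollary \ref{cor:euclid} is the special case in which $\bar g$ is the static Euclidean flow.

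\section{Further discussions}\label{sec:further}

\subsection*{Noncollapsing on $d^*$-balls}

Theorem \ref{thm:entropy}(b) does not require the entropy to be small. It therefore gives a noncollapsing theorem whose constant depends only on an initial ball.

\begin{cor}
Let $\XX$ be complete with $\bnu(B_0(x_0,r),g(0),r^2)\ge-Y$. Suppose that $(x,t)\in B^*(x_0^*,r/4)$, $0<C_1t\le r^2$ and $s\le r/4$. If $|\Rm|\le s^{-2}$ on $B_t(x,s)$, then $|B_t(x,s)|\ge c(n,Y)s^n$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:heat}(c), $B_t(x,s)\subset B^*_t(x_0^*,r/2)$. Thus $\bmu(B_t(x,s),g(t),s^2)\ge-Y-1$ by Theorem \ref{thm:entropy}(b), and Lemma \ref{lem:volume} applies.
\end{proof}

\subsection*{Initial metrics with unbounded curvature}

Lee \cite{Lee25} proved that two complete Ricci flows on a noncompact manifold, with the same initial metric, coincide if both satisfy $|\Rm|\le C/t$. Theorem \ref{thm:pseudo}(b) supplies this bound.

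\begin{cor}
Let $\ep=\ep(n,1)$ be the constant in Theorem \ref{thm:pseudo}. Suppose that $(M,g_0)$ is complete, and that for some $r>0$ we have $\bnu(B(x,r),g_0,r^2)\ge-\ep$ for all $x\in M$. Then any two complete Ricci flows from $g_0$, defined on $[0,T]$ with $T\le\ep^2r^2$, coincide.
\end{cor}

\subsection*{The hypotheses}

In Theorem \ref{thm:pseudo}(b), it is not enough to assume that the initial ball is relatively compact. This is shown by a well-known example of Topping. Cap off a flat cylinder of length $4$ and circumference $\delta$ to obtain a two-sphere. Its Ricci flow becomes extinct at a time of order $\delta$. The lift of this flow to the universal cover of the cylindrical part starts from a flat strip, yet its curvature blows up at a time of order $\delta$.

We do not know whether \eqref{eq:inj} can be removed from Theorem \ref{thm:unique}. Uniqueness for arbitrary complete initial metrics in dimensions $n\ge3$ is likewise not settled by the results above.

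\begin{thebibliography}{CMZ23}

\bibitem[Bam20]{Bam20} R.~H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[CMZ23]{CMZ23} P.-Y. Chan, Z.~Ma and Y.~Zhang, \emph{A local Sobolev inequality on Ricci flows}, J. Funct. Anal. 285 (2023).

\bibitem[CTY11]{CTY11} A.~Chau, L.-F. Tam and C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011), 55--85.

\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem[Che09]{Che09} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem[CZ06]{CZ06} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006), 119--154.

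\bibitem[ChZ23]{ChZ23} L.~Cheng and Y.~Zhang, \emph{Pseudolocality and uniqueness of Ricci flow on almost Euclidean noncompact manifolds}, preprint, 2023.

\bibitem[FL25]{FL25} H.~Fang and Y.~Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem[Ham82]{Ham82} R.~S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem[Ham95]{Ham95} R.~S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995), 545--572.

\bibitem[Kot14]{Kot14} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014), 149--176.

\bibitem[Kot17]{Kot17} B.~Kotschwar, \emph{Short-time persistence of bounded curvature under the Ricci flow}, Math. Res. Lett. 24 (2017), 427--447.

\bibitem[KP11]{KP11} K.~Kuwada and R.~Philipowski, \emph{Non-explosion of diffusion processes on manifolds with time-dependent metric}, Math. Z. 268 (2011), 979--991.

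\bibitem[Lee25]{Lee25} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem[LY86]{LY86} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem[MT10]{MT10} R.~J. McCann and P.~M. Topping, \emph{Ricci flow, entropy and optimal transportation}, Amer. J. Math. 132 (2010), 711--730.

\bibitem[Per02]{Per02} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Rot81]{Rot81} O.~S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. 42 (1981), 110--120.

\bibitem[Shi89]{Shi89} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.

\bibitem[ST22]{ST22} M.~Simon and P.~M. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. 122 (2022), 467--518.

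\bibitem[Top15]{Top15} P.~M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015), 1477--1492.

\bibitem[Wan18]{Wan18} B.~Wang, \emph{The local entropy along Ricci flow, Part A: the no-local-collapsing theorems}, Camb. J. Math. 6 (2018), 267--346.

\bibitem[Wan20]{Wan20} B.~Wang, \emph{The local entropy along Ricci flow, Part B: the pseudo-locality theorems}, arXiv:2010.09981.

\end{thebibliography}

\end{document}
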